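\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\hq}{/\!\!/}
\newcommand{\tX}{\tilde{X}}

\begin{document}
\title{Finitely dominated $H$--spaces are finite}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P45 (Primary) 57Q12, 57R67, 55R70 (Secondary)}

\begin{abstract}
We prove the conjecture that a connected $H$--space with finitely generated integral homology has the homotopy type of a finite CW complex. The proof rests on an $\ell$--adic analogue of the Hopf--Borel theorem for the cochains of an $H$--space, parametrized over the classifying space of its fundamental group. We deduce that such an $H$--space is homotopy equivalent to a closed manifold whenever the $2$--primary torsion of its fundamental group is cyclic.
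\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The study of finite $H$--spaces began with Hopf's discovery \cite{Hop41} that a closed manifold with a multiplication has the rational cohomology of a product of odd spheres. One of its oldest problems runs in the other direction. Call a connected $H$--space $X$ \emph{quasi-finite} if $\bigoplus_n H_n(X;\Z)$ is finitely generated. Browder \cite{Bro61} showed that such a space satisfies Poincar\'e duality, and the question of whether it must be homotopy equivalent to a closed manifold goes back to him. The first obstacle arises before any surgery can be done. A quasi-finite $H$--space is finitely dominated \cite{Mis75}, but it is a finite complex up to homotopy only if Wall's obstruction $w(X)\in\tilde K_0(\Z\pi_1X)$ vanishes \cite{Wal65}. It has long been conjectured that this is always so; see \cite{Mis95,Not99}.

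The same gap is present in Lahtinen's theory of twisted umkehr maps \cite{Lah26}. That theory applies to maps whose homotopy fibres are Costenoble--Waner dualizable, a condition which does not distinguish finite complexes from their retracts, while its geometric description of the umkehr maps requires manifolds. Its principal examples beyond manifolds, the semisimple $\ell$--compact groups, are spaces with a multiplication. Our main result proves the conjecture, and so shows that for $H$--spaces dualizability and finiteness are the same thing. It is proved in Section~\ref{subsec:proofmain}.

\begin{thrm}\label{thm:main}
The following conditions on a connected $H$--space $X$ are equivalent:
\begin{enumerate}[(i)]
\item $X$ is Costenoble--Waner dualizable in the $\infty$--category of spectra;
\item $X$ is quasi-finite;
\item $X$ is homotopy equivalent to a finite CW complex.
\end{enumerate}
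\end{thrm}

The content lies in the implication (ii)~$\Rightarrow$~(iii). Mislin \cite{Mis76} obtained it under restrictions on the fundamental group, and Mislin and Varadarajan \cite{MV79} showed that $w(X)$ always lies in the kernel subgroup $D(\Z\pi_1X)$. Notbohm \cite{Not99} proved it for loop spaces, and Bauer, Kitchloo, Notbohm and Pedersen \cite{BKNP04} went on to show that quasi-finite loop spaces are smooth manifolds. These last two papers use subgroups of $\ell$--compact groups to exhibit $X$ as the total space of a circle fibration. A general $H$--space has no classifying space and no subgroups, so this route is closed.

Our argument determines the Reidemeister torsion of $X$ as well, and this is what is needed to evaluate the surgery obstruction in many cases. In Section~\ref{sec:manifolds} we prove the following result.

\begin{thrm}\label{thm:manifold}
Let $X$ be a quasi-finite $H$--space, and suppose that the $2$--primary torsion subgroup of $\pi_1X$ is cyclic. Then $X$ is homotopy equivalent to a closed PL manifold. If $\pi_1X$ has odd order and the dimension is not $2$ modulo $4$, the manifold may be taken to be smooth and stably parallelizable.
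\end{thrm}

Cappell and Weinberger \cite{CW88} proved earlier that finite $H$--spaces are topological manifolds for certain fundamental groups, among them the $p$--groups of odd order and the infinite groups with cyclic $2$--torsion. We do not settle Browder's question when the $2$--torsion is noncyclic, nor do we settle its smooth version in general.

What replaces the circle fibration? Suppose that $\pi=\pi_1X$ is finite, let $\tX$ be the universal cover, and fix a prime $\ell$. We regard $C^*(\tX;\Z_\ell)$ as a complex parametrized over $B\pi$, that is, as an object of the derived category of $\Z_\ell\pi$. This category is given the tensor product over $\Z_\ell$ with the diagonal action. A class $Y\in H^{2N}(B\pi;\Z_\ell)$ is a map $\Sigma^{-2N}\Z_\ell\to\Z_\ell$, and we write $L(Y)$ for its cofibre. If $Y$ is the Euler class of an oriented sphere bundle, then $L(Y)$ is the complex of fibrewise cochains of that bundle. Our structure theorem, proved in Section~\ref{sec:structure}, says that $\tX$ behaves like a fibre product of such odd sphere bundles, up to a harmless torsion summand. The \emph{rank} of $X$ is the number of exterior generators of $H^*(X;\Q)$.

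\begin{thrm}\label{thm:structure}
Let $X$ be a quasi-finite $H$--space of rank $r$ with finite fundamental group $\pi$, and let $k=\dim_{\F_\ell}(\pi\otimes\F_\ell)$. Then $k\le r$, and there are classes $Y_1,\dots,Y_r\in H^*(B\pi;\Z_\ell)$ of even degree at least $4$ and a finitely generated free graded $\Z_\ell$--module $T$ with trivial action such that
\begin{equation}\label{eq:structure}
C^*(\tX;\Z_\ell)\simeq\bigl(L(Y_1)\otimes\dots\otimes L(Y_r)\bigr)\oplus\bigl(K\otimes T\otimes\Z/\ell\bigr),
\end{equation}
where $K=L(Y_1)\otimes\dots\otimes L(Y_k)$. Moreover:
\begin{enumerate}[(i)]
\item on the first summand, the equivalence is the cup product of maps $L(Y_i)\to C^*(\tX;\Z_\ell)$ which extend the unit;
\item $K$ is a perfect complex of $\Z_\ell\pi$--modules;
\item if $r=k$, then the Sylow $\ell$--subgroup of $\pi$ is elementary abelian, and $Y_1,\dots,Y_k$ are powers of the elements of a basis of $H^2(B\pi;\Z_\ell)$.
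\end{enumerate}
\end{thrm}

For $X=PU(n)$ with $n$ a power of $\ell$, the $Y_i$ are the classes $\binom{n}{j}y^j$, $2\le j\le n$, obtained by restricting Chern classes to the centre of $SU(n)$. In general there is no classifying space to restrict from, and we extract the $Y_i$ from the Bockstein spectral sequence instead. The methods are those of Browder \cite{Bro59,Bro61,Bro63a}, and the one deep input is the theorem of Lin and Kane on even-dimensional generators, recalled as Theorem~\ref{thm:LK}. Tensor products of the complexes $L(Y)$ are familiar from the work of Benson and Carlson \cite{BC94}, and the use of Reidemeister torsion to study $w(X)$ goes back to Mislin \cite{Mis76}.

Section~\ref{sec:hopf} collects what we need about differential Hopf algebras. In Section~\ref{sec:bockstein} we compare the cohomology of $X$ with that of $B\pi$, and in Section~\ref{sec:structure} we deduce Theorem~\ref{thm:structure}. Section~\ref{sec:finiteness} constructs a canonical rational trivialization of the determinant of $C^*(\tX;\Z)$ and shows that it is integral at every prime. Section~\ref{sec:manifolds} contains the surgery argument.

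\subsection*{Notations and conventions}
Spaces have the homotopy type of CW complexes. $H$--spaces are connected, and no associativity is assumed. Elements of graded objects are homogeneous unless stated otherwise, and they are called odd or even according to their degree. Tensor products of complexes are derived. We write $A^+$ for the part of positive degree of $A$, and $M[\ell^s]$ for the kernel of $\ell^s$ on $M$.

\section{Differential Hopf algebras}\label{sec:hopf}

This section is pure algebra. By a \emph{Hopf algebra} we mean a finite-dimensional, connected, graded-commutative $\F_\ell$--algebra $E$ with a counital algebra map $\psi\colon E\to E\otimes E$, which need not be coassociative. We put $\bar\psi(x)=\psi(x)-x\otimes1-1\otimes x$. A \emph{differential} on $E$ is a derivation $d$ of degree one which squares to zero and commutes with $\psi$. The homology $H(E)$ is then again a Hopf algebra.

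\subsection{Odd extensions}
For a sub-Hopf algebra $A\subset E$, let $E\hq A=E/A^+E$. We recall the proof of the following lemma from \cite{MM65} in order to make clear that it does not use coassociativity.

\begin{lemma}\label{lm:free}
Any lift of a basis of $E\hq A$ is a basis of $E$ as an $A$--module.
\end{lemma}
\begin{proof}
The lifts $e_j$ generate by Nakayama's lemma. Suppose that $\sum a_je_j=0$ with all $a_j\neq0$. Apply the $A$--linear map $E\to E\otimes E\to E\otimes(E\hq A)$, and take the component of highest degree in the second factor. This gives $\sum a_j\otimes\bar e_j=0$, summed over the $e_j$ of highest degree, which is absurd.
\end{proof}

In particular, if $w\notin A$ and $\bar\psi(w)\in A\otimes A$, then $A[w]$ is a sub-Hopf algebra with $A$--basis $1,w,\dots,w^{h-1}$ for some $h\ge2$. If $w^2\in A$, then $h=2$.

\begin{defn}
We say that $E$ is \emph{odd over} a sub-Hopf algebra $B$ if $E$ is generated by $B$ and odd elements, and $B$ contains the square of every odd element.
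\end{defn}

If $E$ is odd over $B$, we obtain a chain of sub-Hopf algebras
\begin{equation}\label{eq:chain}
B=E_{(0)}\subset\dots\subset E_{(m)}=E,\qquad E_{(i)}=E_{(i-1)}\oplus E_{(i-1)}x_i,
\end{equation}
by letting $x_i$ be an odd element of least degree outside $E_{(i-1)}$. Indeed, $E_{(i-1)}$ then contains all elements of degree less than $|x_i|$, so $\bar\psi(x_i)\in E_{(i-1)}\otimes E_{(i-1)}$. When $B=\F_\ell$, this shows that $E$ is an exterior algebra on odd generators.

\begin{lemma}\label{lm:prim}
Suppose that $E$ is odd over $B$. If $u\in E^+$ is even and $\bar\psi(u)\in B\otimes B$, then $u\in B$.
\end{lemma}
\begin{proof}
If not, then $u=a+bx_i$ for some $i$, with $a,b\in E_{(i-1)}$ and $b\ne0$. The algebra $E_{(i)}^{\otimes2}$ is free over $E_{(i-1)}^{\otimes2}$ on $1$, $x_i\otimes1$, $1\otimes x_i$ and $x_i\otimes x_i$. The coefficient of $1\otimes x_i$ in $\bar\psi(u)$ is $\psi(b)-1\otimes b$, and it must vanish. Hence $b$ has degree zero and $u$ is odd, a contradiction.
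\end{proof}

\subsection{Passage to homology}
The next two lemmas are in the spirit of \cite{Bro63a}.

\begin{lemma}\label{lm:gen}
Let $E$ be a differential Hopf algebra, and let $Z$ be a subalgebra of even cycles which contains the even boundaries and the squares of all odd elements. Suppose that $E$ is generated by $Z$ and odd elements. Then $H(E)$ is generated by the image of $Z$ and $m$ odd elements, for some $m$ such that $(1+t)^m$ divides the Poincar\'e polynomial of $E$.
\end{lemma}
\begin{proof}
We reach $E$ from $\F_\ell$ through differential sub-Hopf algebras, adjoining one element at a time. Given such a subalgebra $E'\ne E$, choose an element $x$ of least degree outside $E'$ which is odd or lies in $Z$. Then $\bar\psi(x)\in E'\otimes E'$. If $x\in Z$, adjoin $x$. If $x$ is odd and one of $dx$ and $x^2$ lies outside $E'$, adjoin that element; it lies in $Z$, and its reduced coproduct lies in $E'\otimes E'$. Otherwise adjoin $x$.

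When an element $w\in Z$ is adjoined, $E'[w]=\bigoplus_{a<h}E'w^a$ as complexes. Thus $H(E'[w])$ is generated by $H(E')$ and $w$.

When an odd element $x$ is adjoined, $E'[x]=E'\oplus E'x$, so the Poincar\'e polynomial is multiplied by $1+t^{|x|}$. The class $c=[dx]\in H(E')$ is primitive, because $\bar\psi(dx)=d\bar\psi(x)$. It therefore generates a sub-Hopf algebra $\F_\ell[c]/(c^h)$ with $h\ge1$. By Lemma~\ref{lm:free}, the annihilator of $c$ in $H(E')$ is generated by $c^{h-1}$. The exact sequence
\[
0\longrightarrow H(E')/(c)\longrightarrow H(E'[x])\longrightarrow\operatorname{Ann}(c)\cdot x\longrightarrow0
\]
now shows that $H(E'[x])$ is generated over $H(E')$ by $1$ and one odd element.
\end{proof}

\begin{lemma}\label{lm:trans}
Let $E$ be a differential Hopf algebra which is odd over a sub-Hopf algebra $B$ consisting of even cycles. Then $H(E)$ is odd over the image of $B$, and $E$ is generated by $B$ and odd elements $x$ with $dx\in B$. If all the structure is bigraded, these elements may be taken to be bihomogeneous.
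\end{lemma}
\begin{proof}
For the first claim, apply Lemma~\ref{lm:gen} with $Z$ generated by $B$ and the even boundaries. For the second, consider the chain \eqref{eq:chain}, and assume inductively that $dx_j\in B$ for $j<i$. Then $E_{(i-1)}$ is closed under $d$, and $\bar\psi(dx_i)=d\bar\psi(x_i)$ is a boundary in $E_{(i-1)}^{\otimes2}$. Since $E$ is odd over $E_{(i-1)}$, Lemma~\ref{lm:prim} gives $dx_i\in E_{(i-1)}$. The class of $dx_i$ is an even primitive in $H(E_{(i-1)})$. By the first claim and Lemma~\ref{lm:prim}, it lies in the image of $B$. After subtracting an element of $E_{(i-1)}$ from $x_i$, we therefore have $dx_i\in B$. In the bigraded case all choices can be made bihomogeneous.
\end{proof}

\section{The cohomology of an $H$--space over its fundamental group}\label{sec:bockstein}

In this section and the next, $X$ is a quasi-finite $H$--space with finite fundamental group $\pi$, and $q\colon X\to B\pi$ is the $H$--map with fibre $\tX$. The group $\pi$ is abelian and acts trivially on the cohomology of $\tX$. Since $X$ is finitely dominated, $\tX$ is a simply connected finite $H$--space. The goal is to find generators for the cohomology of $X$ whose integral Bocksteins come from $B\pi$.

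Write $H^2(B\pi;\Z_\ell)$ as a direct sum of cyclic groups with generators $y_1,\dots,y_k$ of orders $\ell^{a_1},\dots,\ell^{a_k}$, and put $\calS=\Z_\ell[y_1,\dots,y_k]$. The ring $H^*(B\pi;\F_\ell)$ is free over $\calS/\ell$ on the square-free monomials in classes $u_1,\dots,u_k$ of degree one. Here $u_i^2\in\calS/\ell$, and $\beta u_i$ equals $y_i$ if $a_i=1$ and vanishes otherwise. Put
\[
H=H^*(X;\Z_\ell),\qquad E=H^*(X;\F_\ell),
\]
and let $B$ and $I$ be the image and the kernel of $\calS\to H$. The $y_i$ are primitive in $H$.

Let $(E_s,\beta_s)_{s\ge1}$ be the Bockstein spectral sequence of $X$, with $E_1=E$ and $\beta_1=\beta$. It is a spectral sequence of Hopf algebras \cite{Bro61}, and the image $B_s$ of $B$ in $E_s$ is a sub-Hopf algebra of even cycles. Writing $\delta\colon E\to H$ for the integral Bockstein, we have the following standard facts.
\begin{itemize}
\item The kernel of $H\to E_s$ is $\ell H+H[\ell^{s-1}]$, and this map is onto for large $s$.
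\item The image of $\beta_s$ is the image of $H[\ell^s]$.
\item If $\delta x=\ell^{s-1}v$, then $x$ survives to $E_s$ and $\beta_sx=[v]$.
\end{itemize}

\subsection{The universal cover}
Let $A\subset E$ be the image of $H^*(B\pi;\F_\ell)$, and put $\bar E=E\hq A$. This is a differential Hopf algebra under $\beta$. The kernel of $\calS/\ell\to E$ is a Hopf ideal of finite codimension. It is therefore generated by $\lambda_1^{N_1},\dots,\lambda_k^{N_k}$, for some basis $\lambda_1,\dots,\lambda_k$ of the linear forms and some powers $N_i$ of $\ell$. Since $q$ is $2$--connected, $N_i\ge\ell$, and the $u_i$ remain independent in $E$. Adjoining the $u_i$ to $B_1$ one at a time and using Lemma~\ref{lm:free}, we find that
\[
A=H^*(B\pi;\F_\ell)/(\lambda_1^{N_1},\dots,\lambda_k^{N_k}).
\]

For $R=\Z_\ell$ or $\F_\ell$, let $\calD(R)$ be the derived category of $R\pi$. The object $q_*R=C^*(\tX;R)$ is an algebra in $\calD(R)$, and maps $\Sigma^{-j}R\to q_*R$ are classes in $H^j(X;R)$. We define $L(Y)$ for $Y\in H^{2N}(B\pi;R)$, $N>0$, as in the introduction. Its cohomology is $R$ in degrees $0$ and $2N-1$. If $q^*Y=0$, choose a cocycle representing $Y$ which vanishes on the base point, and a cochain $c$ on $X$ with $dc=q^*Y$. This extends the unit to a map
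\begin{equation}\label{eq:LY}
L(Y)\longrightarrow q_*R.
\end{equation}
It sends the generator in degree $2N-1$ to the class $z$ of $c|_{\tX}$, and $z$ transgresses to $Y$ in the usual sense. The following is a form of Browder's covering space theorem \cite{Bro59}.

\begin{prop}\label{prop:cover}
For any choice of maps \eqref{eq:LY} for the classes $\lambda_i^{N_i}$, the object $q_*\F_\ell$ is a direct sum of shifts of $\bar K=\bigotimes_iL(\lambda_i^{N_i})$. The ring $H^*(\tX;\F_\ell)$ contains $\bar E$, and it is free over $\bar E$ on the square-free monomials in the resulting classes $z_1,\dots,z_k$.
\end{prop}
\begin{proof}
Lift a basis of $\bar E$ to elements $e_j\in E$. Multiplication gives a map $\bigoplus_j\Sigma^{-|e_j|}\bar K\to q_*\F_\ell$. The $\lambda_i^{N_i}$ form a regular sequence, so $H^*(B\pi;\bar K)=A$. By Lemma~\ref{lm:free}, our map is an isomorphism on $H^*(B\pi;-)$. Its cofibre is a bounded complex with unipotent action on cohomology. If it were nonzero, its lowest cohomology group would have nonzero invariants, and these would contribute to $H^*(B\pi;-)$. So the map is an equivalence, and both claims follow.
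\end{proof}

\begin{thrm}[Lin \cite{Lin76,Lin78}, Kane \cite{Kan86}; see also \cite{Kan88}]\label{thm:LK}
Let $W$ be a simply connected finite $H$--space, and let $Q^*$ be the module of indecomposables of $H^*(W;\F_\ell)$. If $\ell$ is odd, then $Q^{\ev}=\sum_j\beta\mathcal P^jQ^{2j+1}$. If $\ell=2$, then $Q^{\ev}=0$.
\end{thrm}

\begin{prop}\label{prop:evengen}
The algebra $\bar E$ is generated by its odd elements and their Bocksteins.
\end{prop}
\begin{proof}
Put $F=H^*(\tX;\F_\ell)$, and suppose first that $\ell$ is odd. Then $F$ is the tensor product of $\bar E$ with the exterior algebra on the $z_i$, so $QF=Q\bar E\oplus\langle z_1,\dots,z_k\rangle$. By Theorem~\ref{thm:LK}, every even element of $Q\bar E$ is the Bockstein of an element of $QF$ of degree $1$ modulo $\ell$. The $z_i$ have degree $2N_i-1\equiv-1$ modulo $\ell$, so this element lies in $Q\bar E$.

Now let $\ell=2$, and let $\bar E'\subset\bar E$ be generated by the odd elements and their Bocksteins. The class $\Sq^{2N_i-2}z_i$ transgresses to $\Sq^{2N_i-2}\lambda_i^{N_i}$. This vanishes, since $N_i\ge2$ and the total square of $\lambda_i^{N_i}$ is $\lambda_i^{N_i}+\lambda_i^{2N_i}$. Hence $\Sq^{2N_i-2}z_i$ lies in $\bar E$, and $z_i^2=\beta\Sq^{2N_i-2}z_i$ lies in $\bar E'$. By Theorem~\ref{thm:LK}, the algebra $F$ is generated by the $z_i$ and the odd elements of $\bar E$. So the square-free monomials in the $z_i$ span $F$ over $\bar E'$. As they form a basis over $\bar E$, we conclude that $\bar E'=\bar E$.
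\end{proof}

\begin{cor}\label{cor:odd}
The algebra $H(\bar E)$ is exterior on odd generators, and $E_s$ is odd over $B_s$ for all $s\ge2$.
\end{cor}
\begin{proof}
The square of an odd class $x$ is zero for odd $\ell$, and equals $\beta\Sq^{|x|-1}x$ for $\ell=2$. We may therefore apply Lemma~\ref{lm:gen} to $\bar E$, with $Z$ generated by the even Bocksteins, and to $E$, with $Z$ generated by these and $B_1$. This gives the first claim and the case $s=2$ of the second. Lemma~\ref{lm:trans} gives the remaining cases.
\end{proof}

\subsection{Purity}
A relation among the $y_i$ in mod $\ell$ cohomology might a priori fail to lift to an integral relation. We show that this does not happen.

\begin{prop}\label{prop:pure}
The graded $\Z_\ell$--module $B$ is a direct summand of $H$. Consequently, the cross product $B\otimes_{\Z_\ell} B\to H^*(X\times X;\Z_\ell)$ is injective.
\end{prop}
\begin{proof}
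Assume the first claim in degrees less than $n$, where $n>0$ is even. By the K\"unneth theorem, the cross product embeds $B'=\bigoplus_{0<j<n}B^j\otimes_{\Z_\ell} B^{n-j}$ as a direct summand of $H^n(X\times X;\Z_\ell)$. Write $\bar\mu^*$ for the reduced coproduct on integral cohomology.

Suppose that $b\in B^n$ and $b=\ell^su$, with $u\in H^n$ and $s\ge1$. Since the $y_i$ are primitive, $\ell^s\bar\mu^*u=\bar\mu^*b$ lies in $B'$. Hence $\bar\mu^*u$ is the sum of an element of $B'$ and an element killed by $\ell^s$. The class of $u$ in $E_{s+1}$ thus has reduced coproduct in $B_{s+1}\otimes B_{s+1}$. By Corollary~\ref{cor:odd} and Lemma~\ref{lm:prim}, it lies in $B_{s+1}$. This says that $u\in B+\ell H+H[\ell^s]$, so that $b\in\ell^sB+\ell^{s+1}H$. We have shown that
\[
B^n\cap\ell^sH^n\subset\ell^sB^n+(B^n\cap\ell^{s+1}H^n).
\]
The group $B^n$ is finite, so $B^n\cap\ell^sH^n=0$ for large $s$. Descending induction gives $B^n\cap\ell^sH^n=\ell^sB^n$ for all $s$. A finite pure subgroup is a direct summand, which completes the induction. The last claim follows from the K\"unneth theorem.
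\end{proof}

\subsection{Admissible generators}
Call an odd class $x\in E$ \emph{admissible} if $\delta x\in B$. Reductions of odd integral classes are admissible, and admissible classes map to cycles in $\bar E$.

\begin{lemma}\label{lm:hit}
Let $s\ge1$, and let $x\in E_s$ be odd with $\beta_sx\in B_s$. Then some admissible class $x'$ survives to $E_s$ and satisfies $\beta_sx'=\beta_sx$.
\end{lemma}
\begin{proof}
Let $b\in B$ represent $\beta_sx$. Then $b\in\ell H+H[\ell^s]$, so $\ell^sb\in\ell^{s+1}B$ by Proposition~\ref{prop:pure}. After changing $b$ by an element of $\ell B$, we have $\ell^sb=0$. Now choose $x'$ with $\delta x'=\ell^{s-1}b$.
\end{proof}

\begin{prop}\label{prop:adm}
The algebra $H(\bar E)$ is generated by the images of admissible classes.
\end{prop}
\begin{proof}
We claim first that, for $s\ge2$, the algebra $E_s$ is generated by $B_s$ and the admissible classes which survive to $E_s$. For large $s$ this follows from Corollary~\ref{cor:odd}, as all classes are then integral. Assume it for $s+1$. By Lemma~\ref{lm:trans}, $E_s$ is generated by $B_s$ and odd elements $x$ with $\beta_sx\in B_s$. With $x'$ as in Lemma~\ref{lm:hit}, the difference $x-x'$ is a cycle. It is therefore a polynomial in admissible classes and elements of $B_s$, plus an odd element of the image of $\beta_s$. The latter is the class of an integral element, and hence of an admissible one. This proves the claim.

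Next we show that $H(\bar E)$ is generated by the images of odd classes $x\in E$ with $\beta x\in B_1$. Filter $(E,\beta)$ by the ideals $F^t=A^{\ge t}E$. The filtration is compatible with the product and the coproduct, so it gives a spectral sequence $(G_t,d_t)$ of bigraded Hopf algebras. By Lemma~\ref{lm:free}, $G_1=A\otimes H(\bar E)$, and this is odd over $B_1$ by Corollary~\ref{cor:odd}. Let $G_t^0\subset H(\bar E)$ be the part of $G_t$ of filtration zero. By Lemma~\ref{lm:trans}, the algebra $G_t^0$ is generated by odd elements $\xi$ such that $d_t\xi$ is the class of some $b\in B_1$.

If $d_t\xi=0$, then $\xi\in G^0_{t+1}$. Otherwise $t=|b|=|\xi|+1$, since the filtration of $b$ equals its degree. A representative $x\in E$ of $\xi$ then satisfies $\beta x-b\in F^{t+1}+\beta F^1$. As $F^{t+1}$ vanishes in degree $t$, we may alter $x$ by an element of $F^1$ so that $\beta x=b$. For large $t$, all elements of $G_t^0$ are represented by cycles. Descending induction on $t$ gives our assertion about $G_1^0=H(\bar E)$.

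Finally, let $x\in E$ be odd with $\beta x\in B_1$, and choose $x'$ by Lemma~\ref{lm:hit}. Then $x-x'$ defines a class in $E_2$. By the first paragraph, the image of this class under $E_2\to H(\bar E)$ is a polynomial in admissible classes. The same then holds for the image of $x$.
\end{proof}

\section{The parametrized cochains of an $H$--space}\label{sec:structure}

We now assemble the classes found above into the equivalence \eqref{eq:structure}, and then examine the extreme case $r=k$.

\subsection{Construction of the equivalence}\label{subsec:construction}
By Proposition~\ref{prop:pure}, we have $B\cap\ell H=\ell B$. The classes $\lambda_i^{N_i}$ therefore lift to elements $Y_1,\dots,Y_k\in I$. Choose maps $L(Y_i)\to q_*\Z_\ell$ as in \eqref{eq:LY}, with associated classes $z_i\in H^*(\tX;\Z_\ell)$.

By Corollary~\ref{cor:odd} and Proposition~\ref{prop:adm}, there are admissible classes $x_{k+1},\dots,x_{r'}$ such that $H(\bar E)$ is the exterior algebra on their images. They have degree at least $3$, because $\bar E\subset H^*(\tX;\F_\ell)$. Write $\delta x_i=q^*Y_i'$ with $Y_i'\in\calS$, and put $Y_i=\ell Y_i'$. We can lift $x_i$ to a $\Z_\ell$--valued cochain $c_i$ with $dc_i=q^*Y_i$. This gives a map $L(Y_i)\to q_*\Z_\ell$ whose class $z_i$ reduces to $x_i|_{\tX}$ modulo $\ell$.

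Choose classes $w_j\in E$ which lift a basis of a complement to the cycles in $\bar E$. Each defines a map $\Sigma^{-|w_j|-1}\Z/\ell\to q_*\Z_\ell$, whose image in mod $\ell$ cohomology is spanned by $w_j$ and $\beta w_j$. Let $T$ be free on generators of degrees $|w_j|+1$. Multiplying all these maps together, we obtain
\[
\Phi\colon K\otimes\Bigl(\bigl(L(Y_{k+1})\otimes\dots\otimes L(Y_{r'})\bigr)\oplus(T\otimes\Z/\ell)\Bigr)\longrightarrow q_*\Z_\ell .
\]
The square-free monomials in the $x_i$, together with the $w_j$ and the $\beta w_j$, form a basis of $\bar E$. By Proposition~\ref{prop:cover}, $\Phi$ is an isomorphism on the mod $\ell$ cohomology of the underlying complexes. Both sides have finitely generated cohomology over $\Z_\ell$, so $\Phi$ is an equivalence. Since $H^*(\tX;\Q)=H^*(X;\Q)$, counting rational dimensions gives $r'=r$. In particular $k\le r$.

This proves \eqref{eq:structure} and part (i) of Theorem~\ref{thm:structure}. By Proposition~\ref{prop:cover}, $K\otimes\F_\ell$ is a summand of the perfect complex $q_*\F_\ell$. The minimal projective resolution of $K$ over $\Z_\ell\pi$ is therefore bounded, which proves (ii).

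\subsection{The case $r=k$}
Suppose that $r=k$, so that $H(\bar E)=\F_\ell$. We must show that all $a_i$ equal $1$. Part (iii) then follows, since $Y_i$ will equal $\lambda_i^{N_i}$ in $H^*(B\pi;\Z_\ell)$.

Let $J=\{f\in\calS\mid\ell f\in I\}$, and let $\bar J$ be its image in $\calS/\ell$. By Proposition~\ref{prop:pure}, $\bar J$ is the kernel of $\calS/\ell\to E_2$. The spectral sequence $G_t$ shows that $A\to E$ is an isomorphism on $\beta$--homology. Hence $\bar J$ is generated by the $\lambda_j^{N_j}$ and those $y_i$ with $a_i=1$. Since $\bar J$ has finite codimension, it suffices by Nakayama's lemma to prove that $Y_j\in\calS^+J$ for all $j$.

The multiplication of $X$ and Proposition~\ref{prop:pure} show that
\[
Y_j(y\otimes1+1\otimes y)\in I\otimes\calS+\calS\otimes I .
\]
Take the component of polynomial bidegree $(N_j/\ell,\,N_j-N_j/\ell)$ and multiply its two factors together. This gives $\binom{N_j}{N_j/\ell}Y_j\in\calS^+I$. The binomial coefficient is $\ell$ times a unit, so $\ell Y_j\in\calS^+I$. Since $I=(Y_1,\dots,Y_k)+\ell J$, we can write
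\[
\ell Y_j=\ell g+\sum_if_iY_i,\qquad g\in\calS^+J,\quad f_i\in\calS^+.
\]
The $Y_i$ form a regular sequence modulo $\ell$. After subtracting Koszul relations, we may therefore assume that $f_i=\ell f_i'$. Then $Y_j=g+\sum_i f_i'Y_i$ lies in $\calS^+J$. This completes the proof of Theorem~\ref{thm:structure}.\qed

\section{The finiteness obstruction}\label{sec:finiteness}

We shall trivialize the determinant of $C^*(\tX;\Z)$ over $\Q\pi$ and use Theorem~\ref{thm:structure} to see that the trivialization is integral. Signs require some care here, because a sign which varies from one character of $\pi$ to another need not be a unit of the group ring.

\subsection{Torsion}
Let $(M,D)$ be an acyclic $\Z/2$--graded complex of finitely generated modules over a finite product of fields. Choose a contraction $h$ with $h^2=0$, and put
\[
\tau(M,D)=\det(D+h)\colon\det M^{\ev}\xrightarrow{\ \cong\ }\det M^{\odd}.
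\]
Any two such contractions are conjugate by a unipotent automorphism which commutes with $D$, so $\tau$ does not depend on $h$. Short exact sequences of acyclic complexes split, so $\tau$ is multiplicative in them, with no sign. In an algebraic family of acyclic differentials, $\tau$ is a nowhere vanishing regular function. Finally, $(D+h)^2=1$, so that if $M^{\ev}$ is free of rank $m$, then
\begin{equation}\label{eq:shift}
\tau(\Sigma M,-D)=(-1)^m\,\tau(M,D)^{-1}.
\end{equation}

Now let $\Lambda$ be $\Z\pi$ or a direct factor of $\Z_\ell\pi$, and let $C$ be a bounded complex of finitely generated projective $\Lambda$--modules. Let $x$ be an odd $\Lambda$--linear operator on $H(C_\Q)$ with $\ker x=\operatorname{im}x$. Choose a decomposition $C_\Q=H(C_\Q)\oplus U$ with $U$ acyclic, and define
\[
\Delta(C,x)=\tau(H(C_\Q),x)\otimes\tau(U,d)\colon\det C_\Q^{\ev}\longrightarrow\det C_\Q^{\odd}.
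\]
This is independent of the decomposition, since a chain automorphism which induces the identity on cohomology has the same determinant on $C_\Q^{\ev}$ as on $C_\Q^{\odd}$. We call $\Delta(C,x)$ \emph{integral} if it restricts to an isomorphism $\det C^{\ev}\to\det C^{\odd}$. Integrality is preserved by direct sums and homotopy equivalences, and over $\Z\pi$ it can be checked one prime at a time.

\begin{lemma}\label{lm:product}
Let $L$ and $M$ be bounded complexes of finitely generated free $\Lambda$--modules, and suppose that $L$ has Euler characteristic zero. Let $x$ be an operator of odd degree at least $3$ on $H(M_\Q)$ with $\ker x=\operatorname{im}x$. Then $\Delta(L\otimes_\Lambda M,1\otimes x)$ is integral.
\end{lemma}
\begin{proof}
Split $L_\Q$ and $M_\Q$ into their cohomology and acyclic complements, and extend $x$ to $M_\Q$ by zero on the complement. We obtain a decomposition $(L\otimes_\Lambda M)_\Q=V\oplus U$, where $V$ is the cohomology and $U$ is acyclic. It is preserved by $\tilde x=1\otimes x$. Filtering by degree shows that $(U,d+t\tilde x)$ is acyclic for every scalar $t$. Its torsion is a nowhere vanishing polynomial in $t$, and so is constant. Hence
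\[
\Delta(L\otimes_\Lambda M,1\otimes x)=\tau\bigl((L\otimes_\Lambda M)_\Q,\,d+\tilde x\bigr).
\]
Choose bases, and let $a\in\Lambda_\Q^\times$ be the torsion of $(M_\Q,d+x)$. Filter by the degree in $L$ and use \eqref{eq:shift}. The right hand side becomes $\pm a^{\chi(L)}=\pm1$, with one and the same sign in all the factors of $\Lambda_\Q$.
\end{proof}

\subsection{The torsion of an $H$--space}
Let $X$ be a quasi-finite $H$--space of rank $r\ge2$ with finite fundamental group $\pi$. Let $C$ be a bounded complex of finitely generated projective $\Z\pi$--modules equivalent to $C^*(\tX;\Z)$. Then $V=H(C_\Q)$ is an exterior algebra on $r$ odd generators, with trivial action.

Multiplication by an indecomposable element $x\in V^{\odd}$, homogeneous or not, is an acyclic differential on $V$. The indecomposable elements form the complement of a linear subspace of codimension $r\ge2$ in $V^{\odd}$. A nowhere vanishing regular function on such a variety is constant. Therefore
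\[
\Delta(X)=\Delta(C,x)
\]
does not depend on $x$, even if $x$ is allowed to have coefficients in $\Q_\ell$.

\begin{thrm}\label{thm:integral}
The isomorphism $\Delta(X)$ is integral.
\end{thrm}
\begin{proof}
Fix a prime $\ell$, and let $P$ be the Sylow $\ell$--subgroup of $\pi$. The local ring $\Lambda=\Z_\ell P$ is a direct factor of $\Z_\ell\pi$. The complex $C\otimes\Z_\ell$ is acyclic over the complementary factor, so we may work over $\Lambda$. We consider the two summands of \eqref{eq:structure} separately.

The second summand is $(K\otimes T)\otimes_\Lambda(\Lambda\xrightarrow{\ell}\Lambda)$. By Lemma~\ref{lm:product} with $x=0$, it is enough to check that $K\otimes T$ has Euler characteristic zero. If $k\ge1$, this holds for $K$ already. If $k=0$, let $p_E$ and $p_T$ be the Poincar\'e polynomials of $E=\bar E$ and of $T$. Then
\[
p_E(t)=\prod_{i=1}^r(1+t^{|z_i|})+(1+t^{-1})\,p_T(t).
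\]
Since $H(\bar E)$ needs $r$ odd generators, Lemma~\ref{lm:gen} shows that $(1+t)^r$ divides $p_E$. As $r\ge2$, it follows that $p_T(-1)=0$.

By Theorem~\ref{thm:structure}(i), the rational cohomology of the first summand is the exterior algebra on $z_1,\dots,z_r$, and we may take $x$ to be any of the $z_i$.

Suppose that $r>k$. Then $M=L(Y_1)\otimes\dots\otimes L(Y_{r-1})$ is built from shifts of $K$, and so is perfect. The first summand is the cone of $Y_r\colon\Sigma^{-|Y_r|}M\to M$. The class $Y_r$ vanishes rationally. A null-homotopy of it identifies the rationalized cone with
\[
(\Lambda\oplus\Sigma^{1-|Y_r|}\Lambda)\otimes_\Lambda M_\Q .
\]
This identification is the identity on the evident subcomplex and quotient, so it has determinant one. Lemma~\ref{lm:product} now applies with $x=z_1$.

Suppose finally that $r=k$. By Theorem~\ref{thm:structure}(iii), $P$ is a product of $r$ groups of order $\ell$, and $L(Y_i)$ is the cochain complex of a sphere on which the $i$th factor acts freely and the other factors act trivially. Write $P=P_1\times P'$, where $P_1$ is the first factor. The first summand is then $L\otimes_\Lambda M$, where $L$ is induced from the perfect $\Z_\ell P_1$--complex $L(Y_1)$, and $M$ is induced from the perfect $\Z_\ell P'$--complex $L(Y_2)\otimes\dots\otimes L(Y_r)$. Since $\chi(L)=0$, Lemma~\ref{lm:product} applies with $x=z_r$.
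\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}
Finite complexes are Costenoble--Waner dualizable, and a Costenoble--Waner dualizable space has a dualizable suspension spectrum \cite[\S4.3]{Lah26}. Thus (iii)~$\Rightarrow$~(i)~$\Rightarrow$~(ii).

Let $X$ be quasi-finite, and let $X'$ be the cover corresponding to the torsion subgroup of $\pi_1X$. Multiplying by loops which generate a complement of that subgroup gives an equivalence $(S^1)^m\times X'\simeq X$. The space $X'$ is again a quasi-finite $H$--space, so we may assume that $\pi=\pi_1X$ is finite. If the rank is at most one, then by Browder \cite{Bro61,Bro63b} the space $X$ is homotopy equivalent to a point, $S^3$, $S^7$, $\mathbb RP^3$ or $\mathbb RP^7$.

Otherwise Theorem~\ref{thm:integral} gives $\det C^{\ev}\cong\det C^{\odd}$. The ring $\Z\pi$ is commutative and Noetherian, has dimension one, and has no nontrivial idempotents. Hence the determinant is an isomorphism $\tilde K_0(\Z\pi)\to\operatorname{Pic}(\Z\pi)$, and the class of $C$ in $\tilde K_0(\Z\pi)$ vanishes. This class is dual to $w(X)$, so $X$ is homotopy finite by \cite{Wal65}.\qed

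\section{$H$--spaces as manifolds}\label{sec:manifolds}

It remains to prove Theorem~\ref{thm:manifold}. The reductions in Section~\ref{subsec:proofmain} allow us to assume that $\pi$ is finite and that $X$ has rank at least two.

\subsection{The Poincar\'e structure}
By \cite{Bro61,BS62}, $X$ is a Poincar\'e complex with trivial Spivak fibration. This can also be read off from the shear map calculation in the proof of \cite[Thm.~5.2]{Lah26}, which needs only that both shear maps are equivalences. It shows that the Costenoble--Waner dual of $X$ is a constant parametrized spectrum, with fibre $D$, say. Then $D\wedge X_+$ is dual to $X_+$. So $D$ is a finite spectrum whose homology over every field is one-dimensional, that is, a sphere $S^{-n}$. The assertion now follows from \cite{Kle01}. Since $X$ has at least two rational generators, each of degree at least $3$, we have $n\ge6$.

\begin{prop}\label{prop:simple}
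The space $X$ has a finite model for which the Whitehead torsion of Poincar\'e duality lies in $SK_1(\Z\pi)$.
\end{prop}
\begin{proof}
In the cellular bases of a finite model, $\Delta(X)$ is a unit $u\in\Z\pi$, by Theorem~\ref{thm:integral}. Every element of the Whitehead group is the torsion of a homotopy equivalence to another finite complex, so we may choose the model with $u\in\pm\pi$. Let $v\in(\Z\pi)^\times$ be the determinant of the torsion of the duality map.

At a nontrivial character $\rho$ of $\pi$, the complex $C$ is acyclic, and its Reidemeister torsion is $\pm\rho(u)^{\pm1}$. The value $\rho(v)$ is, up to sign, the ratio of the Reidemeister torsions of $C$ and of a shift of its dual. It is therefore a root of unity. At the trivial character, $v$ takes the value $\pm1$. So $v$ has finite order, and $v\in\pm\pi$ by Higman's theorem on the torsion units of abelian group rings.
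\end{proof}

\subsection{Proof of Theorem~\ref{thm:manifold}}
Write $L_n'(\Z\pi)$ for Wall's oriented surgery groups with torsions in $SK_1(\Z\pi)\oplus\pm\pi$. We use the following calculation, in which the multisignature is understood to be zero for odd $n$.

\begin{thrm}[Wall {\cite[\S2.4 and \S3.3]{Wal76}}; see also \cite{HT00}]\label{thm:wall}
Let $\pi$ be a finite abelian group with cyclic Sylow $2$--subgroup. The kernel of the multisignature on $L'_n(\Z\pi)$ is as follows.
\begin{enumerate}[(i)]
\item It is zero if $n\equiv0,1\pmod 4$, or if $n\equiv3\pmod4$ and $|\pi|$ is odd.
\item It is the image of $L_2(\Z)=\Z/2$ if $n\equiv2\pmod4$.
\item If $n\equiv3\pmod4$ and $|\pi|$ is even, it is the image of $L_3(\Z[\Z])=\Z/2$ under a homomorphism from $\Z$ onto the Sylow $2$--subgroup.
\end{enumerate}
\end{thrm}

Since the Spivak fibration is trivial, there is a degree one normal map $f\colon M\to X$ with $M$ a stably framed closed smooth manifold. We may assume that $f$ is an isomorphism on fundamental groups. By Proposition~\ref{prop:simple}, it has a surgery obstruction $\sigma(f)\in L'_n(\Z\pi)$.

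For even $n$, the multisignature of $\sigma(f)$ is the difference of the multisignatures of $\tilde M$ and $\tX$. That of $\tilde M$ vanishes by the $G$--signature theorem, because the action is free and $M$ is stably framed. That of $\tX$ vanishes because the action on cohomology is trivial and the ideal generated by one exterior generator is a Lagrangian. So $\sigma(f)$ lies in the kernel described in Theorem~\ref{thm:wall}.

In case (i), $\sigma(f)=0$, and framed surgery turns $f$ into a homotopy equivalence. This includes the smooth assertion of the theorem. In case (ii), we remove a nonzero obstruction by a connected sum with the PL Kervaire normal map of dimension $n$. In case (iii), choose an embedded $S^1\times D^{n-1}\subset M$ whose core generates the Sylow $2$--subgroup. Replacing it by the product of $S^1$ with the punctured PL Kervaire manifold of dimension $n-1$ changes $\sigma(f)$ by the image of the generator of $L_3(\Z[\Z])$. In every case we obtain a PL normal map to $X$ with vanishing obstruction. As $n\ge6$, surgery \cite{Wal99} produces a closed PL manifold homotopy equivalent to $X$.\qed

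\begin{thebibliography}{BKNP04}

\bibitem[BC94]{BC94} D.~J. Benson and J.~F. Carlson, \emph{Projective resolutions and Poincar\'e duality complexes}, Trans. Amer. Math. Soc. \textbf{342} (1994), 447--488.

\bibitem[BKNP04]{BKNP04} T.~Bauer, N.~Kitchloo, D.~Notbohm and E.~K. Pedersen, \emph{Finite loop spaces are manifolds}, Acta Math. \textbf{192} (2004), 5--31.

\bibitem[Bro59]{Bro59} W.~Browder, \emph{The cohomology of covering spaces of $H$-spaces}, Bull. Amer. Math. Soc. \textbf{65} (1959), 140--141.

\bibitem[Bro61]{Bro61} W.~Browder, \emph{Torsion in $H$-spaces}, Ann. of Math. \textbf{74} (1961), 24--51.

\bibitem[Bro63a]{Bro63a} W.~Browder, \emph{On differential Hopf algebras}, Trans. Amer. Math. Soc. \textbf{107} (1963), 153--176.

\bibitem[Bro63b]{Bro63b} W.~Browder, \emph{Higher torsion in $H$-spaces}, Trans. Amer. Math. Soc. \textbf{108} (1963), 353--375.

\bibitem[BS62]{BS62} W.~Browder and E.~Spanier, \emph{$H$-spaces and duality}, Pacific J. Math. \textbf{12} (1962), 411--414.

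\bibitem[CW88]{CW88} S.~Cappell and S.~Weinberger, \emph{Which $H$-spaces are manifolds? I}, Topology \textbf{27} (1988), 377--386.

\bibitem[Hop41]{Hop41} H.~Hopf, \emph{\"Uber die Topologie der Gruppen-Mannigfaltigkeiten und ihre Verallgemeinerungen}, Ann. of Math. \textbf{42} (1941), 22--52.

\bibitem[HT00]{HT00} I.~Hambleton and L.~R. Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, Surveys on surgery theory, Vol.~1, Princeton Univ. Press, 2000, 225--274.

\bibitem[Kan86]{Kan86} R.~M. Kane, \emph{Implications in Morava $K$-theory}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~340.

\bibitem[Kan88]{Kan88} R.~M. Kane, \emph{The homology of Hopf spaces}, North-Holland, 1988.

\bibitem[Kle01]{Kle01} J.~R. Klein, \emph{The dualizing spectrum of a topological group}, Math. Ann. \textbf{319} (2001), 421--456.

\bibitem[Lah26]{Lah26} A.~Lahtinen, \emph{A theory of twisted umkehr maps}, arXiv:2603.23776.

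\bibitem[Lin76]{Lin76} J.~P. Lin, \emph{Torsion in $H$-spaces. I}, Ann. of Math. \textbf{103} (1976), 457--487.

\bibitem[Lin78]{Lin78} J.~P. Lin, \emph{Torsion in $H$-spaces. II}, Ann. of Math. \textbf{107} (1978), 41--88.

\bibitem[Mis75]{Mis75} G.~Mislin, \emph{Wall's obstruction for nilpotent spaces}, Topology \textbf{14} (1975), 311--317.

\bibitem[Mis76]{Mis76} G.~Mislin, \emph{Finitely dominated nilpotent spaces}, Ann. of Math. \textbf{103} (1976), 547--556.

\bibitem[Mis95]{Mis95} G.~Mislin, \emph{Wall's finiteness obstruction}, Handbook of algebraic topology, North-Holland, 1995, 1259--1291.

\bibitem[MM65]{MM65} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[MV79]{MV79} G.~Mislin and K.~Varadarajan, \emph{The finiteness obstructions for nilpotent spaces lie in $D(\Z\pi)$}, Invent. Math. \textbf{53} (1979), 185--191.

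\bibitem[Not99]{Not99} D.~Notbohm, \emph{The finiteness obstruction for loop spaces}, Comment. Math. Helv. \textbf{74} (1999), 657--670.

\bibitem[Wal65]{Wal65} C.~T.~C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. \textbf{81} (1965), 56--69.

\bibitem[Wal76]{Wal76} C.~T.~C. Wall, \emph{Classification of Hermitian forms. VI. Group rings}, Ann. of Math. \textbf{103} (1976), 1--80.

\bibitem[Wal99]{Wal99} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
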